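# A classification of smooth embeddings of manifolds below the metastable range

Claude

*Autonomous unpublished manuscript*

**Abstract.** All manifolds and embeddings are smooth. Let $E^m(N)$ be the set of isotopy classes of embeddings of a closed $n$-manifold $N$ into $\mathbb R^m$. We describe $E^m(N)$ *for every $N$ when $3m\ge4n+6$*, in terms of framed bordism in the space of maps $N\to S^{m-1}$. For $2m=3n+3$, the first dimension in which spheres knot, the bordism invariant reduces to one characteristic number. This determines *the connected sum action of knots for every closed connected manifold*. For $2m=3n+2$ the same number gives *an embeddability criterion*. The proofs use surgery on the complement. In particular, we answer two questions of A. Skopenkov.

**Corollary.** *(a) Let $N$ be a closed connected 5-manifold with $H_1(N)=0$. Then $E^9(N)$ has $|H_2(N;\mathbb Z_2)|+1$ elements if $N$ is spin, and $|H_2(N;\mathbb Z_2)|$ elements otherwise.*

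*(b) For odd $k\ge3$ there are exactly three isotopy classes of embeddings $S^k\times S^k\to\mathbb R^{3k+1}$.*

## 1. Introduction

**Knotting Problem below the metastable range.**

Throughout, $N$ is a closed $n$-manifold, $n\ge1$ and $m\ge\max(6,n+3)$. We write
$$k:=m-n-1$$
for the dimension of a meridian sphere. Let $\widetilde N:=N\times N-\Delta$, and let $\mathcal E$ be the space of $\mathbb Z_2$-equivariant maps $\widetilde N\to S^{m-1}$. The direction of $f(x)-f(z)$ defines the Haefliger–Wu invariant
$$\alpha:E^m(N)\to\pi_0\mathcal E .$$
It is bijective for $2m\ge3n+4$ and surjective for $2m\ge3n+3$ [Ha63]. Injectivity fails for $2m=3n+3$, that is, for $(n,m)=(2k-1,3k)$. Indeed, by [Ha66],
$$E^{3k}(S^{2k-1})\cong\mathbb Z\ \text{ for $k$ even},\qquad E^{3k}(S^{2k-1})\cong\mathbb Z_2\ \text{ for $k$ odd}.$$
The group of knots $E^m(S^n)$ acts on $E^m(N)$ by embedded connected sum.

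For $2m<3n+4$ explicit smooth classifications have concerned special manifolds. These include knots and links, some knotted tori [Sk06, CRS12], orientable 3-manifolds in $\mathbb R^6$ [Sk08], and orientable 4-manifolds with torsion free $H_1$ in $\mathbb R^7$ [Sk10, CS11, CS16].

General methods are due to Browder and Wall [Wa70] and to Goodwillie, Klein and Weiss [GW99, GK15]. The closest earlier general result is Munson's [Mu05]. Using the calculus of embeddings, he found a complete secondary obstruction in the range considered here. It lies in a twisted bordism group of triples of points. To our knowledge, neither that obstruction nor its indeterminacy has been evaluated for general manifolds.

We start from Skopenkov's paper [Sk10], which applies Kreck's surgery [Kr99] to the complement. That paper raises the problem of describing the action of knots. At the end of its §4 it asks for $E^9(N)$ when $N$ is a 5-manifold, and for $E^{3k+1}(S^k\times S^k)$ when $k$ is odd.

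**Main results.**

A *linking map* is a smooth map $F:N\times N\to\mathbb R^m$ such that $F^{-1}(0)=\Delta$ and the derivative of $F(\cdot,z)$ at $z$ is injective for each $z$. Let $\mathcal L$ be the space of linking maps. An embedding $f$ gives $F_f(x,z):=f(x)-f(z)$. This defines the *linking invariant* $\lambda:E^m(N)\to\pi_0\mathcal L$.

Let $\nu_F$ be the orthogonal complement to the image of the above derivative, and let $\pi:P_F\to N$ be its sphere bundle of small radius. Put
$$B:=\operatorname{Map}(N,\mathbb R^m-0),\qquad h:P_F\to B,\quad h(x,v)(z):=F(x,z)+v .$$
The manifold $P_F$ is (stably) framed, because $TN\oplus\nu_F=\mathbb R^m$. In the same way a loop $a$ in $\mathcal L$ gives a sphere bundle $P_a\to S^1\times N$ with a map to $B$. We frame $P_a$ using the bounding framing of $S^1$. Let $K_j$ be the quotient of the framed bordism group $\Omega^{fr}_j(B)$ by the images of $\Omega^{fr}_j(\mathrm{pt})$ and $\pi_j(B)$.

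**The Bordism Theorem 1.1.** *Let $N$ be any closed $n$-manifold.*

*(a) If $3m\ge4n+5$, then the class of a linking map $F$ lies in the image of $\lambda$ if and only if $[P_F]=0\in K_{m-1}$.*

*(b) If $3m\ge4n+6$, then for each embedding $f$ the Kreck invariant of §3 is a bijection*
$$\lambda^{-1}\lambda(f)\to K_m\big/\{[P_a]\ |\ a\in\pi_1(\mathcal L,F_f)\}.$$

Addendum 3.3 expresses $K_j$ through stable homotopy groups which depend only on $N$ and $m$. In the first two dimensions outside Haefliger's range the answer becomes cohomological. To state it, assume that $N$ is connected and use the following notation.

- $G:=\mathbb Z$ if $k$ is even and $N$ is orientable (we then fix an orientation), and $G:=\mathbb Z_2$ otherwise.
- If $\mathcal E\neq\emptyset$, then $\pi_0\mathcal E$ is a torsor under an abelian group $\Pi_0$, and $\Pi_1:=\pi_1(\mathcal E,\phi)$ does not depend on $\phi$. These are twisted stable cohomotopy groups of $\widetilde N/\mathbb Z_2$. They carry *Whitney homomorphisms* $W:\Pi_j\to H_{n+j-k}(N;G)$, see §5.
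- $y\in H^k(B;G)$ is obtained by pulling back the generator under the evaluation $B\times N\to\mathbb R^m-0$ and integrating over $N$.
- $\Theta:=y^3/6$ if $G=\mathbb Z$, and $\Theta:=y\gamma$ if $G=\mathbb Z_2$. Here $\gamma\in H^{2k}(B;\mathbb Z_2)$ is any class that is non-zero on the subspace $\Omega^nS^{m-1}$ of maps supported in a ball. It exists by Lemma 4.2.

In Theorems 1.2 and 1.3, classes $\phi$ and loops $a$ in $\mathcal E$ are represented by antisymmetric linking maps, uniquely up to homotopy (§4). So $P_\phi$ and $P_a$ are defined. For $G=\mathbb Z$ put $\varkappa(\phi):=\pi_!h^*y^2\in H^k(N)$. This is the Boéchat–Haefliger invariant, in the form used in [Sk10].

**The Action Theorem 1.2.** *Let $N$ be a closed connected $(2k-1)$-manifold, $m=3k$ and $\phi\in\pi_0\mathcal E$. Put $\theta_\phi(a):=\langle\Theta,[P_a]\rangle$.*

*(a) The map $\theta_\phi:\Pi_1\to G$ is a homomorphism, and there is a bijection*
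$$\alpha^{-1}(\phi)\to G/\operatorname{im}\theta_\phi$$
*under which a generator of $E^{3k}(S^{2k-1})$ acts by adding $1$.*

*(b) If $G=\mathbb Z$, then $\theta_\phi(a)=\pm\frac12\langle\varkappa(\phi),W(a)\rangle$.*

*(c) If $G=\mathbb Z_2$, then $\theta_{\phi+b}(a)=\theta_\phi(a)+W(b)\cap W(a)$ for each $b\in\Pi_0$. If in addition $\langle\overline w_{k-1}(N),W(b)\rangle\ne0$ for some $b$, then $\alpha$ is bijective.*

**The Embeddability Theorem 1.3.** *A closed connected $2k$-manifold $N$ embeds into $\mathbb R^{3k+1}$ if and only if $\theta(\phi):=\langle\Theta,[P_\phi]\rangle\in G$ vanishes for some $\phi\in\pi_0\mathcal E$. Moreover,*
$$24\,\theta(\phi)=\langle\overline p_{k/2}(N)+3\varkappa(\phi)^2,[N]\rangle\quad\text{if } G=\mathbb Z,$$
$$\theta(\phi+a+b)+\theta(\phi+a)+\theta(\phi+b)+\theta(\phi)=W(a)\cap W(b)\quad\text{if } G=\mathbb Z_2.$$

Some parts of these statements were known. That the fibers of $\alpha$ in Theorem 1.2 are orbits also follows from [Sk02] and smoothing theory. The new information is the size of the orbits, which for orientable 3-manifolds was found in [Sk08]. The expression $\overline p_{k/2}+3\varkappa^2$ occurs in [BH70, Bo71] as the obstruction to smoothing an embedding with one singular point.

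**Corollary 1.4.** *Let $k\ge3$.*

*(a) Let $N$ be a closed homologically $(k-2)$-connected $(2k-1)$-manifold. There is a surjection $E^{3k}(N)\to H_{k-1}(N;G)$ whose fibers are the orbits of the group of knots.*

- *If $k$ is even, the fiber over $u$ is $\mathbb Z/d(u)\mathbb Z$. Here $d(u)$ is the divisibility of $u$ modulo torsion, and $d(u)=0$ for torsion $u$.*
- *If $k$ is odd and $w_{k-1}(N)\ne0$, each fiber has one element.*
- *If $k$ is odd and $w_{k-1}(N)=0$, one fiber has two elements and all the others have one.*

*(b) For odd $k$ the Whitney invariant $E^{3k+1}(S^k\times S^k)\to\mathbb Z_2\oplus\mathbb Z_2$ does not take the value $(1,1)$.*

The invariant in (b) is known to be injective and to take the other three values, see [Sk10, end of §4] and [Mi72, Sk06]. So Corollary 1.4 implies the Corollary in the abstract.

**Ideas of proof.**

As in [Sk10], we only need the homotopy type of the complement up to the middle dimension. The new observation is that for $3m\ge4n+6$ this type is the same for all embeddings. Namely, the map
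$$\mathbb R^m-fN\to B,\qquad p\mapsto\big(z\mapsto p-f(z)\big),$$
is $(2k-1)$-connected. Surgery over $B$ then gives Theorem 1.1 (§§2, 3). We do not use the disjunction theorems of [GK15].

A bordism class in $B$ can be tested by evaluating maps at one, two and three points [Ar99]. The Symmetry Lemma 4.1 shows that for antisymmetric linking maps the first two tests give zero. In dimension $3k$ the third test is the number $\Theta$. Its use is a secondary version of Massey's method [Ma59], and $\gamma$ is the quadratic class familiar from the Kervaire invariant [Br72]. The calculations are in §5.

## 2. Preliminaries

**Thickenings.**

A *thickening* of a linking map $F$ is a $D^{k+1}$-bundle $T\to N$ together with a smooth extension $\widehat F:T\times N\to\mathbb R^m$ of $F$. We require that $\widehat F$ vanishes only on $\Delta$, and that the derivative of $\widehat F(\cdot,z)$ at $z$ is invertible. This derivative frames $T$, and $\widehat F$ defines a map $\partial T\to B$.

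The standard thickening is a small disk bundle of $\nu_F$ with $\widehat F((x,v),z)=F(x,z)+v$. For any other thickening, the derivative identifies the bundle with $\nu_F$. On a small enough disk bundle, the linear homotopy to the standard thickening then consists of thickenings. This works in families, so any thickening may be used to compute bordism classes.

For an embedding $f$ we use a tubular neighborhood $T$ and the map $p-f(z)$. Take a large ball $D\subset\mathbb R^m$ and put $C_f:=D-\operatorname{Int}T$. The same formula defines $h_f:C_f\to B$.

**Connectivity Lemma 2.1.** *For each linking map $F$, the double mapping cylinder $Z$ of $T\leftarrow P_F\to B$ is $(2k-1)$-connected.*

*Proof.* The space $B$ is $(k-1)$-connected and $k\ge2$. So $Z$ is simply connected by the van Kampen theorem.

Let $N^*$ be the spectrum of stable maps $N_+\to S^{m-1}$. It is $(k-1)$-connected, and $H_i(N^*)=H^{m-1-i}(N)$. By the Freudenthal theorem $B\to\Omega^\infty N^*$ is $(m+k-2)$-connected, and $\Sigma^\infty\Omega^\infty N^*\to N^*$ is $2k$-connected. Hence the slant product with the evaluation class is an isomorphism $\widetilde H_i(B)\to H^{m-1-i}(N)$ for $i\le2k-1$.

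The map $\widehat F$ vanishes transversally along $\Delta\subset T\times N$ and nowhere else. Therefore the composition
$$H_{i+1}(Z,B)=H_{i+1}(T,P_F)\xrightarrow{\ \partial\ }\widetilde H_i(B)\to H^{m-1-i}(N)$$
is, up to sign, Lefschetz duality in $T$. So $\partial$ is an isomorphism for $i\le2k-1$, and the lemma follows. ∎

**Surgery in the complement.**

**Surgery Lemma 2.2.** *Let $X$ be a compact framed $d$-manifold bounded by a homotopy sphere, where $6\le d\le4k-1$. For even $d$ assume that the signature or the Kervaire invariant of $X$, respectively, is zero. Suppose that $X=Y\cup V$, where $(Y,Y\cap V)$ is $(T,\partial T)$ for a linking map or $(T\times I,\partial T\times I)$ for a path of linking maps. Suppose that the corresponding map $Y\cap V\to B$ extends to $h:V\to B$. Then framed surgeries over $B$ in the interior of $V$ make $X$ contractible.*

*Proof.* Put $r=[d/2]$, so that $r\le2k-1$. By surgery below the middle dimension, make $h$ an $r$-connected map. Then $V$ and $X$ are simply connected, and $H_i(Z,X)=H_i(B,V)=0$ for $i\le r$. By Lemma 2.1, $X$ is $(r-1)$-connected and the map
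$$\pi_{r+1}(B,V)\cong H_{r+1}(B,V)\cong H_{r+1}(Z,X)\to H_r(X)$$
is onto. So *every class in $H_r(X)$ is represented by a sphere in $V$ that is null-homotopic in $B$.*

Let $d=2r+1$. By [KM63, §§5, 6], $H_r(X)$ is killed by a sequence of framed surgeries on embedded spheres in prescribed homology classes. We take each sphere in $V$ as above, embedded by general position. Such a surgery keeps $h$ an $r$-connected map, so the process can be continued.

Let $d=2r$. By [KM63, §§7, 8] there is a half-rank direct summand of $H_r(X)$ on which the intersection form and its quadratic refinement vanish. Represent a basis of it by spheres in $V$ as above. The Whitney trick in $V$ makes them embedded and disjoint. The obstruction to a framed surgery depends only on the homology class in $X$, so it vanishes. These surgeries make $X$ contractible. ∎

The inequalities $m\le4k-1$ and $m+1\le4k-1$ are equivalent to $3m\ge4n+5$ and $3m\ge4n+6$, respectively.

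## 3. Kreck invariant and proof of the Bordism Theorem 1.1

**Construction of the invariant.**

Let $F=(F_t)$ be a path in $\mathcal L$ from $F_{f_0}$ to $F_{f_1}$. Its thickenings form $T\times I$. For $i=0,1$ glue $T\times i$ to the tubular neighborhood of $f_i$ in $D\times i$. We obtain
$$X_F:=(T\times I)\cup(D\times I),\qquad M_F:=\partial X_F=C_{f_0}\cup(\partial T\times I)\cup C_{f_1}\cup(\partial D\times I).$$
The manifold $X_F$ maps to $S^1=I\cup I$, and the tangent bundle along the fibers is trivialized. Together with the bounding framing of $S^1$, this frames $X_F$ and $M_F$. Thus $M_F$ is the usual difference of the framed bordisms $C_{f_1}$ and $C_{f_0}$, whose boundaries are identified along the path.

The first three pieces of $M_F$ are already mapped to $B$. On the last piece use $p-(1-t)f_0(z)-tf_1(z)$. *The Kreck invariant* of the path is
$$\mu(F):=[M_F]\in K_m .$$
It depends only on the homotopy class of the path, and it has the following properties.

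- It is additive under concatenation. Indeed, the two copies of the middle complement $C$ cancel through $C\times I$.
- For a loop $a$ it equals $[P_a]$, for the same reason.
- It vanishes for an isotopy $f_t$, because then $M_F$ bounds $\bigcup_t C_{f_t}\times t$.

For $f'\in\lambda^{-1}\lambda(f)$ take $\mu$ of any path from $F_f$ to $F_{f'}$. By these properties we obtain a well-defined map to the quotient in Theorem 1.1(b).

**Isotopy Lemma 3.1.** *If $3m\ge4n+6$ and $\mu(F)=0$, then $f_0$ and $f_1$ are isotopic.*

*Proof.* Since $M_F$ bounds $X_F$, its class in $\Omega_m^{fr}(\mathrm{pt})$ is zero. So its class in $\Omega^{fr}_m(B)$ is spherical. Change the map to $B$ on a ball in $\partial D\times I$ so that $M_F$ bounds a framed manifold $V\to B$.

Put $X:=(T\times I)\cup_{\partial T\times I}(-V)$. Then $\partial X=\partial(D\times I)$, and $N\times I\subset X$ joins $f_0N\times0$ to $f_1N\times1$. If $m+1$ is even, cancel the signature or the Kervaire invariant of $X$ by a boundary connected sum along $\partial D\times I$ with a framed manifold bounded by a homotopy sphere. Map the new summand to a point.

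By Lemma 2.2 we may make $X$ contractible, hence a ball. By the disk theorem $X\cong D\times I$ by a diffeomorphism that is the identity on $D\times\partial I$. So $f_0$ and $f_1$ are concordant. In codimension at least three concordant embeddings are isotopic [Hu70]. ∎

**Realization Lemma 3.2.** *Let $3m\ge4n+5$, and let $V\to B$ be a framed bordism from $P_F$ to a map of the standard sphere $S^{m-1}$. After adding a closed framed manifold with a constant map, and after surgeries over $B$, the manifold $V$ becomes the complement $C_{f'}$ of an embedding $f'$. Moreover, its framing and its map to $B$ deform to those of $C_{f'}$, by a deformation that restricts on $P_F$ to a path from $F$ to $F_{f'}$.*

*Proof.* Put $X=T\cup V$. Adding the closed framed manifold $-(X\cup D^m)$ to $V$ makes the surgery obstruction zero. By Lemma 2.2 we may then identify $X$ with $D$, preserving orientation. This defines $f'$.

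The framing of the ball $X$ is homotopic to the standard one. Since $n\le m-3$, along $N$ this homotopy can be given by isomorphisms $\varphi_t(z):T_zX\to\mathbb R^m$.

The thickening of $F$ and the map $V\to B$ combine to a map $H_0:X\times N\to\mathbb R^m$. Put $H_1(p,z)=p-f'(z)$. For $i=0,1$ the map $H_i(\cdot,z)$ vanishes only at $z$, where its derivative is $\varphi_i(z)$.

On a small ball around $z$, join $H_0(\cdot,z)$ to $H_1(\cdot,z)$ through maps with a single zero and derivative $\varphi_t(z)$. The rest of $X$ deformation retracts to the boundary of that ball, continuously in $z$. So the homotopy extends to a homotopy $H_t$ on $X\times N$ with no further zeros. Its restriction to $T\times N$ is a path of thickenings, and its restriction to $V\times N$ is the required deformation. ∎

*Proof of the Bordism Theorem 1.1.* (a) For $F=F_f$ the complement $C_f$ is a bordism from $P_F$ to a sphere. Conversely, let $[P_F]=0$ in $K_{m-1}$. Since $P_F$ bounds $T$, its class in $\Omega_{m-1}^{fr}(B)$ is spherical. So Lemma 3.2 applies.

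(b) Injectivity follows from additivity and Lemma 3.1.

To prove surjectivity, take a closed framed $m$-manifold $M'\to B$ and apply Lemma 3.2 to $V=C_f\sqcup M'$. The Kreck invariant of the resulting path is represented by $V\cup_{\partial T}(-C_f)$, with the two boundary spheres joined by some framed cylinder over $B$. So it differs from $[M']$ by the class of a framed $S^{m-1}$-bundle over $S^1$. Since $B$ is simply connected, a surgery on a section turns this bundle into a framed homotopy sphere over $B$. The class of such a sphere is zero in $K_m$. ∎

**The answer in terms of Hopf invariants.**

This subsection is not used later. Write $\mathcal D_rC:=(C^{\wedge r})_{h\Sigma_r}$.

**Addendum 3.3.** *Let $m\ge n+4$ and $3m\ge4n+6$. Let $f$ be an embedding and $C=C_f$. Then*
$$K_j\cong\pi^S_j(\mathcal D_2C)\oplus\pi^S_j(\mathcal D_3C)\quad\text{for } j\le m.$$
*Linking maps ($i=0$) and loops at $F_f$ ($i=1$) that coincide with $F_f$ near $\Delta$ correspond, up to homotopy of the same kind, to stable maps $\delta:\Sigma^iN_+\to C$. We have $[P_\delta]=(s\delta,\,sH\delta)$. Here $H\delta:\Sigma^iN_+\to\mathcal D_2C$ is the Hopf invariant, and $s$ is duality followed by multiplication:*
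$$\{\Sigma^iN_+,\mathcal D_rC\}\cong\pi^S_{m-1+i}(C\wedge\mathcal D_rC)\to\pi^S_{m-1+i}(\mathcal D_{r+1}C).$$

*Proof.* By duality $\Sigma^\infty C\simeq N^*$, so $B\to\Omega^\infty\Sigma^\infty C$ is $(m+1)$-connected. Snaith's splitting $\Sigma^\infty(\Omega^\infty\Sigma^\infty C)_+\simeq\bigvee_{r\ge0}\mathcal D_rC$ is multiplicative [LMS86, VII.5]. Constant and spherical classes project isomorphically to the terms $r=0,1$. The terms $r\ge4$ are $m$-connected. This gives $K_j$.

Let $\delta$ be the stable difference of the two maps to $S^{m-1}$. It is a complete invariant because $2n+1\le2m-4$. Then $h=h_f+\delta\pi$. The class $h_f$ has components $1,h_f,0,0,\dots$ in the splitting. So the components of $h$ for $r=2,3$ are $h_f\cdot\delta\pi$ and $h_f\cdot(H\delta)\pi$, plus terms that factor through $\pi$. The latter vanish on the fundamental class, because the sphere bundle bounds the disk bundle. Finally, $(h_f,\pi)_*[\partial T]\in\pi_{m-1}^S(C\wedge N_+)$ is the duality class. ∎

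## 4. Proof of Theorem 1.2(a) and of the embeddability criterion

From now on $N$ is connected.

**Formal embeddings.**

A *formal embedding* is a linking map with $F(x,z)=-F(z,x)$. Let $\mathcal F$ be the space of formal embeddings. Compactify $\widetilde N$ to $\overline N$ by adding the unit tangent bundle. Up to a contractible choice, a formal embedding is an equivariant map $\overline N\to S^{m-1}$ whose boundary values come from a monomorphism $TN\to\mathbb R^m$.

The inclusion of the Stiefel manifold $V_{m,n}$ into the space of odd maps $S^{n-1}\to S^{m-1}$ is $(2k+1)$-connected [HH62]. Hence $\mathcal F\to\mathcal E$ is $(2k+1-n)$-connected. So it is bijective on $\pi_0$ for $n=2k$, and on $\pi_0$ and $\pi_1$ for $n=2k-1$.

Evaluation at two points defines a homomorphism
$$e:\widetilde\Omega_j^{fr}(B)\to\operatorname*{colim}_r\,[S^{j+r}\wedge(N\times N)_+,\ S^r\wedge S^{m-1}\wedge S^{m-1}]^{\mathbb Z_2}.$$
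Here $\mathbb Z_2$ permutes the factors and acts trivially on the suspension coordinates. Let $S_\infty\subset B$ be the sphere of constant maps.

**Symmetry Lemma 4.1.** *(a) If $F$ is a path in $\mathcal F$ joining two embeddings, then $e[M_F]=0$.*

*(b) If $F\in\mathcal F$, then $e([P_F]-[S_\infty])=0$.*

*Proof.* (a) Let $c_t(z,z')$ be the linear interpolation between the midpoints $(f_i(z)+f_i(z'))/2$ for $i=0,1$. Define $\Phi:X_F\times N\times N\to\mathbb R^m\times\mathbb R^m$ by
$$\Phi=\begin{cases}\big(\widehat F_t(p,z),\ \widehat F_t(p,z')\big)&\text{on } T\times I,\\[2pt] \big(p-c_t-\tfrac12F_t(z,z'),\ \ p-c_t+\tfrac12F_t(z,z')\big)&\text{on } D\times I.\end{cases}$$
The two formulas agree on $T\times\partial I$. By antisymmetry $\Phi$ is equivariant. On $M_F$ it is the evaluation map, up to a linear homotopy on $\partial D\times I$.

Call a point *bad* if one of the two components of $\Phi$ vanishes there. In $T\times I$ the bad points are $p=z$ and $p=z'$. In $D\times I$ they are $p=c_t\pm\frac12F_t(z,z')$. We shall match neighborhoods of these two sets and remove them by a surgery.

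For $p=(x,v)\in T$ put
$$R:=\widehat F_t(p,z')-\widehat F_t(p,z)-F_t(z,z')=F_t(x,z')+F_t(z',z)+F_t(z,x).$$
Then $R=0$ for $t=0,1$, for $x=z$ and for $x=z'$. Also $|\partial_xR|\le \mathrm{const}\cdot d(z,z')$, while $|\widehat F_t(p,z)|\ge\mathrm{const}\cdot d(p,z)$.

Choose $0<\delta\ll\rho\ll1$. Choose a function $\chi$ with values in $[\frac12,1]$ that equals $\frac12$ on $[0,\rho]$ and $1$ on $[2\rho,\infty)$. Let $U\subset T\times N\times N$ be the set where $p$ is $\delta$-close to $z$ or to $z'$. Put $\sigma:=\chi(d(z,z'))$ in the first case and $\sigma:=1-\chi(d(z,z'))$ in the second. On $U\times I$ define
$$g:=c_t+\sigma\big(\widehat F_t(p,z)+\tfrac12F_t(z,z')\big)+(1-\sigma)\big(\widehat F_t(p,z')-\tfrac12F_t(z,z')\big)\in D.$$
The map $g$ is invariant under the exchange of $z$ and $z'$. It sends the bad points of $T\times I$ onto those of $D\times I$. For $t=0,1$ it is the inclusion of the tubular neighborhood.

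For fixed $t,z,z'$ the derivative of $g$ is close to the framing of $T$, and $g$ is an embedding. Indeed, for $d(z,z')\le\rho$ it is nearly linear on the $2\rho$-ball around $z$. For $d(z,z')\ge\rho$ the two $\delta$-balls have disjoint images.

We have
$$\Phi\circ g=\Phi+\big((1-\sigma)R,\ -\sigma R\big).$$
Each component of the last term is at most half as long as the corresponding component of $\Phi$. For $d(z,z')\le2\rho$ this follows from the estimates above. For $d(z,z')\ge2\rho$ and $p$ near $z$, the first component of the correction is zero, and the second has size $O(\delta)$, compared with at least $\mathrm{const}\cdot\rho$. The case of $p$ near $z'$ is symmetric.

Therefore we can deform $\Phi$ on $U\times I$, without changing the bad set, so that $\Phi=\Phi\circ g$ on $U'\times I$. Here $U'\subset U$ is a smaller invariant neighborhood of the bad set, with smooth boundary.

Now $(U'\times I)\cup g(U'\times I)\cong U'\times S^1$ is a neighborhood of all the bad points. On it the map $\Phi$ factors through the fold $S^1\to I$. Up to a small homotopy, so does the trivialization along the fibers. Hence $\Phi$ and the framing extend to
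$$L:=\big(X_F\times N\times N-\operatorname{Int}U'\times S^1\big)\cup\partial U'\times D^2,$$
and $L$ has no bad points.

Throughout, the involution acts only on the coordinates $z,z'$. So $L$ embeds invariantly, with an invariant normal framing, into the product of $N\times N$ and a Euclidean half-space with the trivial action. Its Pontryagin–Thom collapse followed by $\Phi$ is an equivariant null-homotopy of $e[M_F]$.

(b) Repeat the argument with $T\sqcup(-D)$ in place of $X_F$, with $c=0$, and with $(D^1,S^0)$ in place of $(D^2,S^1)$. ∎

**The cubic class.**

Choose three disjoint small balls in $N$. Inserting a generator of $\pi_k(\Omega^nS^{m-1})$ in each of them defines a map $\tau:S^k\times S^k\times S^k\to B$. Give each sphere the bounding framing.

**Cube Lemma 4.2.** *Suppose that $N$ admits a linking map. Then the class $\gamma$ exists, and each $\xi\in\widetilde\Omega^{fr}_{3k}(B)$ with $e\xi=0$ satisfies*
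$$\langle\Theta,\xi\rangle\in G\qquad\text{and}\qquad\xi=\langle\Theta,\xi\rangle\,[\tau].$$

*Proof.* We use Arone's tower for $\Sigma^\infty\operatorname{Map}_*(K,S^{m-1})$, where $K$ is a finite $n$-complex [Ar99, AK02]. It has the following properties.

- The $r$-th stage consists of compatible $\Sigma_i$-equivariant maps $K^{\wedge i}\to\Sigma^\infty(S^{m-1})^{\wedge i}$ for $i\le r$.
- The evaluation map to the $r$-th stage is $((r+1)k-1)$-connected.
- The $r$-th layer consists of the equivariant maps for $i=r$ that are trivial on the fat diagonal.

Take $K=N_+$. The map to the second stage induces $e$. The map to the third stage is bijective on $\pi_{3k}$. So in degree $3k$ the kernel of $e$ is a quotient of $\pi_{3k}$ of the third layer.

The latter group is the top compactly supported cohomology of the space of unordered triples of distinct points of $N$, with integer coefficients twisted by $\mathrm{sign}^{m-1}$. It is isomorphic to $G$. A generator is a map of degree one supported near one triple.

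This generator is the image of $[\tau]$. Indeed, $\tau$ comes from $K=S^n\vee S^n\vee S^n$. For this $K$ the tower splits as a product, according to which of the three spheres occur in a wedge summand of $K^{\wedge i}$. If one sphere is missing, the evaluation factors through $S^k\times S^k$ and kills the fundamental class. The remaining component has degree one.

Thus $\xi$ is a multiple of $[\tau]$, and $2[\tau]=0$ if $G=\mathbb Z_2$. It remains to check that $\langle\Theta,[\tau]\rangle=1$. Orient the spheres so that $\tau^*y=y_1+y_2+y_3$. For $G=\mathbb Z$ this gives $\tau^*y^3=6y_1y_2y_3$.

Now work modulo 2. The class $h^*y$ is non-zero on the fibers of $P_F\to N$, so $\overline w_{k+1}(N)=0$. Let $y'\in H^{k+1}(\operatorname{Map}(N,S^m))$ be the analogue of $y$. Then $Sq^{k+1}y'$ is the integral over $N$ of the evaluation class times $\overline w_{k+1}(N)$, so it vanishes. Hence $y'$ lifts to the homotopy fiber $Y$ of
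$$Sq^{k+1}:K(\mathbb Z_2,k+1)\to K(\mathbb Z_2,2k+2).$$

We have $\Omega Y\simeq K(\mathbb Z_2,k)\times K(\mathbb Z_2,2k)$. The fundamental class of the second factor is not a cohomology suspension, because $Sq^{k+1}\neq0$ on $K(\mathbb Z_2,k+1)$. So it is not primitive, and its reduced coproduct is $y\otimes y$. Its pull-back $\gamma$ under $B\to\Omega\operatorname{Map}(N,S^m)\to\Omega Y$ is therefore non-zero on the square of the bottom class in the Pontryagin ring of $\Omega^nS^{m-1}$.

This square generates $H_{2k}(\Omega^nS^{m-1};\mathbb Z_2)\cong\mathbb Z_2$. So every admissible $\gamma$ satisfies $\tau^*\gamma=y_1y_2+y_1y_3+y_2y_3$. Hence $\tau^*(y\gamma)=3y_1y_2y_3\ne0$. ∎

Let $G=\mathbb Z$. Let $\Lambda$ be a point or a circle such that $Q:=\Lambda\times N$ has dimension $2k$. A family of linking maps over $\Lambda$ gives a bundle $\nu$ over $Q$, its sphere bundle $P$, and the class $\varkappa=\pi_!y^2$. Orient the fibers so that $\pi_!y=1$.

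The Euler class $\epsilon$ of the tangent bundle along the fibers satisfies $\pi_!\epsilon=2$ and $\epsilon^2=p_{k/2}(\nu)$. So rationally $2y=\epsilon+\varkappa$. Taking the cube gives
$$24\,\langle\Theta,[P]\rangle=\langle p_{k/2}(\nu)+3\varkappa^2,[Q]\rangle. \tag{1}$$
For $\Lambda=S^1$ the Pontryagin number vanishes, because $\nu$ is stably a pull-back from $N$.

*Proof of the criterion and of the first formula in Theorem 1.3.* Here $3m\ge4n+5$. If $\phi=\alpha(f)$, then $P_\phi$ is bordant to $S_\infty$, so $\theta(\phi)=0$. Conversely, Lemmas 4.1(b) and 4.2 give
$$[P_\phi]=[S_\infty]+\theta(\phi)[\tau].$$
If $\theta(\phi)=0$, then Theorem 1.1(a) provides an embedding. The formula is (1). ∎

**The action of knots.**

Now let $(n,m)=(2k-1,3k)$, so that $3m\ge4n+6$. For a path $F$ in $\mathcal F$ joining two embeddings, put $\theta(F):=\langle\Theta,[M_F]\rangle\in G$. This number is additive, vanishes on isotopies, and equals $\theta_\phi(a)$ on loops. By Lemmas 4.1(a), 4.2 and 3.1,
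$$\text{if }\theta(F)=0,\text{ then the ends of }F\text{ are isotopic.}\tag{2}$$

**Knot Lemma 4.3.** *There is an isomorphism $\theta$ from $E^m(S^n)$ to $\mathbb Z$ ($k$ even) or to $\mathbb Z_2$ ($k$ odd) with the following property. For each embedding $f$ of $N$ and each knot $g$, some path $F$ in $\mathcal F$ from $f$ to $f\#g$ has $\theta(F)=\theta(g)$ in $G$.*

*Proof.* Assume that $fN\cap3D^m=3D^n$. Assume that the knot is tied inside $\frac12D^n$, with image inside $\frac12D^m$. Let $f_t$ be the linear homotopy from $f$ to $f\#g$.

The map $f_t(x)-f_t(z)$ satisfies the conditions for a formal embedding when $x$ or $z$ is outside $\operatorname{Int}D^n$, and also when $t=0,1$. The deleted product of $D^n$ is equivariantly homotopy equivalent to its subspace of pairs with a point on the boundary. (Push the two points apart along their line.) Hence the map extends equivariantly over the remaining pairs. By the connectivity result of [HH62] we can make it linear near the diagonal, relative to the boundary. This gives a path $F$, whose restriction to $D^n\times D^n$ depends only on $g$.

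Outside $2D^m$ the manifold $M_F$ is filled by $(C_f-\operatorname{Int}2D^m)\times I$, with the map $p-f_t(z)$. So $M_F$ is homologous to a cycle built inside $2D^m$.

This cycle lies in the space $B'$ of pairs $(p,u)$, where $p\in2D^m$ and $u:3D^n\to\mathbb R^m-0$ equals $p-z$ on the boundary. Neither $B'$ nor the cycle depends on $N$ or $f$. The map $B'\to B$ extends $u$ by $p-f(z)$. Up to homotopy it is the inclusion $\Omega^nS^{m-1}\subset B$.

The restrictions of $y$ and $\gamma$ to $B'$ also do not depend on $N$ or $f$. So $\theta(F)$ is the image in $G$ of the value $\theta(g)$ obtained for the standard sphere.

For $N=S^n$ the space $\mathcal E$ is $(k-1)$-connected, so $\mathcal F$ is simply connected. Hence $\theta(g)$ is an isotopy invariant of $g$. It is additive by what we have just proved, and injective by (2). For odd $k$ this finishes the proof, since $E^m(S^n)\cong\mathbb Z_2$.

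For even $k$, Theorem 1.1(b) gives a knot $g$ and a path in $\mathcal L$ from the standard sphere to $g$ with Kreck invariant $[\tau]$. It differs from a path in $\mathcal F$ by a loop in $\mathcal L$. On such a loop $\Theta$ vanishes by (1), because $H^k(S^1\times S^n)=0$. So $\theta(g)=1$. ∎

*Proof of Theorem 1.2(a).* By [Ha63] we have $\phi=\alpha(f)$ for some $f$. Send $f'\in\alpha^{-1}(\phi)$ to $\theta(F)$, where $F$ is any path in $\mathcal F$ from $f$ to $f'$. This is well defined modulo $\operatorname{im}\theta_\phi$. The map is injective by additivity and (2). By Lemma 4.3 it is equivariant with respect to knots, and hence surjective. ∎

## 5. Calculations and proof of Corollary 1.4

**The Whitney invariant.**

We have $2n+1\le2m-4$. So when computing $\pi_0\mathcal E$ and $\pi_1\mathcal E$ we may replace $S^{m-1}$ by the space of paths from $\infty$ to $0$ in $\Omega^\infty\Sigma^\infty(\mathbb R^m\cup\infty)$. Then $\mathcal E$ becomes a torsor under the infinite loop space $\mathcal G$ of equivariant maps from $\widetilde N$ to the space of loops at $\infty$. By definition $\Pi_j=\pi_j\mathcal G$. Modifications with disjoint supports add in these groups.

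Let $F,F'$ be families of linking maps over $\Lambda$, a point or a circle, and let $Q=\Lambda\times N$. Let $A\subset\Lambda\times\overline N$ be the set where their directions are opposite. Generically $A$ is a submanifold of dimension $\dim Q-k$.

Let $p(t,x,z):=(t,x)$. The involution $v\mapsto-v$ of the unit tangent bundle acts freely on $\partial A$ and preserves $p$. For oriented $N$ it multiplies the orientation of $\partial A$ by $(-1)^{m+n}=(-1)^{k+1}$. So we obtain a class
$$W(F,F'):=p_*[A]\in H_{\dim Q-k}(Q;G).$$
It depends only on the homotopy classes of $F$ and $F'$ as families in $\mathcal L$. For two embeddings $A$ is the double point set of the linear homotopy, so this is the usual Whitney invariant.

For formal embeddings $A$ is dual to the primary difference of equivariant maps. Hence we get homomorphisms $W$ on $\Pi_0$ and $\Pi_1$. For a loop we compare with the constant loop, and the resulting class comes from $N$.

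Let $F,F'$ be formal embeddings, and let $\beta:\Lambda\times N\times N\to[0,1]$ be a symmetric function equal to $1$ near the image of $A$. Then $F+\beta(F'-F)$ is a family of formal embeddings, linearly homotopic to $F'$. We say that the difference has been *concentrated near $A$*.

**Lemma 5.1.** *Let $F,F',F''$ be families of formal embeddings.*

*(a) If $G=\mathbb Z$, then $\varkappa(F')-\varkappa(F)=\pm2\,PD\,W(F,F')$.*

*(b) Let $G=\mathbb Z_2$ and $\dim Q=2k$. Obtain $F'''$ from $F$ by making both of the modifications that give $F'$ and $F''$. Then the sum of the numbers $\langle\Theta,[P]\rangle$ for the four families is $W(F,F')\cap W(F,F'')$.*

*Proof.* (a) Concentrate the difference near $A$, and remove a thin neighborhood of $p(\partial A)$ from $Q$. The removed set has codimension $k+1$, so restriction is injective on $H^k$. Over the rest the two sphere bundles coincide. By the definition of $y$, its two pull-backs differ there by $\pm\pi^*PD\,W(F,F')$. Now square and apply $\pi_!$.

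(b) Let $A,A'$ correspond to $F',F''$. Generically their images in $\Lambda\times N\times N$ are disjoint. Also $p(A)$ and $p(A')$ meet transversally in finitely many points, each with one interior preimage in $A$ and one in $A'$. Concentrate both differences, and let $F'''$ be $F$ plus both of them.

The fiber of $P$ over $(t,x)$ and its map to $B$ depend only on $F_t(x,\cdot)$. So the four cycles cancel in pairs, except over small boxes $D^k\times D^k$ around the points of $p(A)\cap p(A')$. Choose each box so that $p(A)$ and $p(A')$ meet it in $0\times D^k$ and $D^k\times0$.

Over such a box the four copies of $D^k\times D^k\times S^k$ glue to a map $S^k\times S^k\times S^k\to B$. As a function of $z\in N$, it is nearly independent of the parameters outside three disjoint small balls. These balls surround $x$ and the two partners of $x$ in $A$ and $A'$.

On each ball the map depends, up to homotopy, on only one of the three spheres, and it has degree $\pm1$. For the ball around $x$ this holds because the fiber is a meridian. For the other two it holds by the transversality defining $A$ and $A'$. So the map is homotopic to $\tau$ up to orientations, and each box contributes $1$. ∎

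Lemma 5.1(b) with $\Lambda$ a point is the second formula of Theorem 1.3.

*Proof of Theorem 1.2(b).* By Lemma 5.1(a), the class $\varkappa$ of a loop $a$ is $\varkappa(\phi)\pm2\,dt\cdot PD\,W(a)$, where $dt$ generates $H^1(S^1)$. Substitute this into (1). ∎

*Proof of Theorem 1.2(c).* Apply Lemma 5.1(b) to the constant loop $\phi$, the loop $a$ and the constant loop $\phi+b$. Constant loops contribute zero, so we get the formula.

Rotating $\mathbb R^m$ through a full turn in a 2-plane gives, for each $\psi\in\pi_0\mathcal E$, a loop $\rho_\psi\in\Pi_1$ at $\psi$. Since $\psi=\alpha(f)$ for some $f$, this loop is an isotopy. Hence $\theta_\psi(\rho_\psi)=0$.

For this loop $A$ occurs at the half turn, and consists of the pairs for which $f(x)-f(z)$ is parallel to the 2-plane. This is the double point manifold of a generic projection $N\to\mathbb R^{m-2}=\mathbb R^{n+k-1}$. The double points of a generic map $N\to\mathbb R^{n+c}$ form a cycle in $N$ that is dual modulo 2 to $\overline w_c(N)$ [Ro73]. So $W(\rho_\psi)=PD\,\overline w_{k-1}(N)$, and the formula gives
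$$\theta_\phi(\rho_{\phi+b})=\langle\overline w_{k-1}(N),W(b)\rangle.\tag{3}$$
If the right side is non-zero for some $b$, then every $\theta_\phi$ is onto. So $\alpha$ is bijective by part (a). ∎

**Highly connected manifolds.**

Let $N$ be homologically $(c-1)$-connected, where $c\ge2$. Put
$$\mathcal H_i:=H^{2n-i}\big(\widetilde N/\mathbb Z_2;\pi_{m-1}(S^{m-1})\big).$$
By Lefschetz duality this is the equivariant homology of $(N\times N,\Delta)$, with coefficients twisted by the sign $(-1)^{k+1}$.

The difference of the two projections is an anti-invariant chain map $C_*(N\times N,\Delta)\to\widetilde C_*(N)$. On homology it is onto, and it is bijective in degrees below $2c$. Therefore, for $i<2c$,
$$\mathcal H_i\cong\bigoplus_j\widetilde H_{i-j}\big(N;H_j(\mathbb Z_2;\mathbb Z^{(k)})\big),\tag{4}$$
where $\mathbb Z_2$ acts on $\mathbb Z^{(k)}=\mathbb Z$ by $(-1)^k$.

The projection to the term $j=0$ is $W$. For odd $k$ the term $j=1$ is zero. The same chain map shows that the cohomology of $\widetilde N/\mathbb Z_2$, with any coefficients twisted through $\mathbb Z_2$, vanishes above degree $2n-c$.

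*Proof of Corollary 1.4(a).* Here $c=k-1$, so $2n-c=m-1$ and $k<2c$. Obstruction theory gives $\Pi_0\cong\mathcal H_{k-1}$ and an exact sequence
$$\Pi_0\xrightarrow{\ \eta\ }\Pi_1\to\mathcal H_k\to0,$$
where $\eta$ is multiplication by the stable Hopf map. By (4), the map $W:\Pi_0\to H_{k-1}(N;G)$ is an isomorphism and $W:\Pi_1\to H_k(N;G)$ is onto. For odd $k$ the kernel of the latter map is $\eta\Pi_0$.

Let $k$ be even. By Theorem 1.2, the class $\frac12\varkappa(\phi)$ takes integer values on $H_k(N)$. By Lemma 5.1(a) we can therefore choose $\phi_0$ for which these values are zero. Then
$$\operatorname{im}\theta_{\phi_0+b}=W(b)\cap H_k(N)=d(W(b))\,\mathbb Z .$$

Let $k$ be odd. Note that $\overline w_{k-1}=w_{k-1}$. If this class is non-zero, apply Theorem 1.2(c).

Suppose that it is zero. The difference $\rho_{\phi+b}-\rho_\phi$ is the loop in $\mathcal G$ obtained by rotating $b$. The rotation acts through a stable cohomotopy class of $\widetilde N/\mathbb Z_2$ whose restriction to a point is $\eta$. Since $b$ has the top filtration $m-1$, this difference equals $\eta b$. So by (3) each $\theta_\phi$ vanishes on $\eta\Pi_0=\ker W$.

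Hence $\theta_\phi(a)=u(\phi)\cap W(a)$ for a unique class $u(\phi)\in H_{k-1}(N;\mathbb Z_2)$. By Theorem 1.2(c) we have $u(\phi+b)=u(\phi)+W(b)$, so $u$ is a bijection. The fiber $\alpha^{-1}(\phi)$ has two elements if $u(\phi)=0$, and one element otherwise. ∎

*Proof of Corollary 1.4(b).* Here $c=k$ and again $2n-c=m-1$. So $W$, taken relative to the standard embedding, identifies $\pi_0\mathcal E$ with $H_k(S^k\times S^k;\mathbb Z_2)$. The classes $(0,0)$, $(1,0)$ and $(0,1)$ are realized by embeddings [Sk06], so $\theta$ vanishes on them. By Theorem 1.3,
$$\theta(1,1)=(1,0)\cap(0,1)=1.$$
Hence $(1,1)$ is not realized. ∎

Embeddings of 4-manifolds in $\mathbb R^7$ and of 5-manifolds in $\mathbb R^8$ lie outside the range of Theorem 1.1(b). In particular, the question on $E^8(N)$ from [Sk10, §4] is not answered here.
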